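# An output-polynomial algorithm for continuous linear programs with constant coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider continuous linear programs with a constant coefficient matrix and with right hand sides and costs that are linear in time, allowing impulse controls. Their optimal solutions are piecewise linear, and may need exponentially many pieces. We give a deterministic algorithm that computes exact optimal primal and dual solutions in time polynomial in the input size and in the least number of pieces of an optimal solution. No non-degeneracy, Slater or boundedness assumption is needed. The same method finds an $\varepsilon$-optimal solution in time polynomial in the input size, in $\log(1/\varepsilon)$, and in the least number of pieces of any $\varepsilon$-optimal solution. As a consequence, the fluid job shop with holding costs is solvable exactly in polynomial time for every fixed number of machines. The results extend to piecewise data. Unless P = NP, the exact result does not extend to costs that are quadratic in time.

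## 1 Introduction

We give an exact algorithm, with running time polynomial in the sizes of the problem and of its solution, for the following dual pair:

$$
\text{M-CLP}\qquad \max \int_{0-}^T(\gamma+(T-t)c)^\top dU(t)\quad\text{s.t.}\quad AU(t)\le\beta+bt,\quad 0\le t\le T, \tag{1}
$$

$$
\text{M-CLP}^*\qquad \min \int_{0-}^T(\beta+(T-t)b)^\top dP(t)\quad\text{s.t.}\quad A^\top P(t)\ge\gamma+ct,\quad 0\le t\le T. \tag{2}
$$

The cumulative controls $U,P$ are non-negative, non-decreasing and right continuous, with $U(0-)=P(0-)=0$. The $K\times J$ matrix $A$, the vectors $\beta,b,\gamma,c$ and the horizon $T>0$ are rational, with total encoding length $L$.

This formulation is due to Shindin and Weiss [18, 19]. They showed that if both problems are feasible then there are optimal solutions with finitely many *breakpoints*, that is, times in $(0,T)$ at which the control jumps or changes its rate. Let $N$ be the least number of breakpoints of an optimal solution of (1). Let $N(\varepsilon)\le N$ be the least number for a feasible solution whose value is within $\varepsilon$ of the optimum. We prove two main results.

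- **Exact solution (Theorem 7.2).** Optimal solutions of (1) and (2), each with at most $N$ breakpoints, can be computed in time polynomial in $L$ and $N$.
- **Approximate solution (Theorem 6.1).** For $0<\varepsilon<1$, a feasible solution within $\varepsilon$ of the optimum can be computed by solving $O\big((N(\varepsilon)+1)(L^{O(1)}+\log(1/\varepsilon))\big)$ linear programs (LPs), each on a grid with at most that many intervals.

The algorithms are not given $N$ or $N(\varepsilon)$. Listing an optimal solution takes at least $N$ steps. Hence a class of M-CLP problems can be solved in polynomial time if and only if it has optimal solutions of polynomial size.

### 1.1 Background and motivation

Bellman [4] introduced continuous linear programs in 1953. Anderson [1] introduced the separated subclass, SCLP, as a model of job shop scheduling. In the form used by Weiss [22] it reads

$$
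\begin{aligned}
\max\ &\int_0^T\big((\gamma+(T-t)c)^\top u(t)+d^\top x(t)\big)\,dt\\
\text{s.t. }&\int_0^tGu(s)\,ds+Fx(t)\le\alpha+at,\qquad Hu(t)\le b,\qquad u(t),x(t)\ge0 .
\end{aligned} \tag{3}
$$

There have been two main approaches to these problems.

The first is to discretize time. Pullan [15] introduced a pair of discretizations that bound the optimal value from both sides, and an improvement step that patches two solutions together. He later proved convergence [17]. Philpott and Craddock [14] refined the grid adaptively, and Luo and Bertsimas [11] let the breakpoints vary in a non-convex quadratic program. We know of no polynomial bound, in $L$, $N$ and $\log(1/\varepsilon)$, for any of these methods. For networks with holding costs, Fleischer and Sethuraman [8] obtain cost $(1+\varepsilon)\mathrm{OPT}+\delta$ in time polynomial in the input, $1/\varepsilon$ and $\log(1/\delta)$.

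The second approach is to pivot. Weiss [22] solved (3) exactly by following the optimal solution as the horizon grows from $0$ to $T$. Shindin and Weiss [19] solved (1), (2) by following it along a line of boundary parameters. Their algorithm assumes non-degeneracy, and their bound on the number of pivots is
$$\binom{4(K+J)}{2(K+J)}\,2^{\binom{K+J}{K}} .$$

Optimal solutions are often short. In the experiments of [20], the average number of intervals is between $1.1$ and $1.4$ times the number of buffers. Neither approach was known to find a short solution quickly. Pivoting may pass through very long solutions on its way to a short one (Proposition 8.3). For discretization, the difficulty stressed in [20] is that one does not know where the grid has to be fine.

### 1.2 Overview and contribution

We show that the solution on a coarse grid reveals where to refine it.

The key is a quadratic growth property (Corollary 4.2). Although the objective is linear in $U$, the constraints are jointly convex in $(t,U)$. We may therefore average two solutions while they run on different clocks, and the objective is quadratic under such averages. Suppose that $c^\top U(t)$ is concave, and that its slope drops by $\kappa$ at distance $d$ from $0$, $T$ and every optimal breakpoint. We show that this loses at least $\kappa d^2/2$ in the objective, and that such losses add up.

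A midpoint discretization gives a feasible solution that loses at most $\sum_i\kappa_i\tau_i^2/8$, where $\tau_i$ are the interval lengths and $\kappa_i$ are the drops in slope. Comparing the two estimates shows that most of this sum comes from intervals within a few lengths of an optimal breakpoint or of an endpoint. There are only $O(N+1)$ such dyadic intervals of each length. Bisection guided by the terms of the sum therefore converges exponentially fast. The exact breakpoints are recovered by continued fractions, and two further LPs certify the result.

Several ingredients are borrowed. Our two discretizations, and the formula for the gap, are variants of those of Pullan [15]. Our averaging extends his patching step, in which, roughly, one solution is sampled at the midpoints of the other's intervals. Refinement by local error indicators is standard; see [14, 6]. When different times are not coupled, the problem is a parametric LP, for which an output-sensitive method is classical [7]. The new contributions are the quadratic growth inequality, the resulting localization of the error, and the complexity bounds.

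The results are theoretical. We have not implemented the algorithm or optimized the polynomials.

### 1.3 Applications and extensions

**Fluid job shops and re-entrant lines.** With a fixed number of machines, these problems are solved exactly in polynomial time. The number of buffers is arbitrary, as are the rational processing times and holding costs (Theorem 8.1).

**Continuous network programs.** For a totally unimodular $A$ and integer rates $b,c$, the running time is polynomial in $L$ and in the magnitudes of $b$ and $c$ (Theorem 8.2).

**Piecewise data.** Piecewise constant matrices, and piecewise linear costs and right hand sides, are covered by Theorem A.1. An extension to piecewise data is proposed in [19]. A solver for such problems is assumed as a subroutine in [5].

**More general objective functions.** Shindin and Weiss [19] also propose extending their algorithm to analytic data. With quadratic costs the problem is already NP-hard, even when a single impulse is optimal (Theorem A.2).

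### 1.4 Outline of the rest of the paper

Section 2 runs the algorithm on a small example. Section 3 describes the solutions as paths, Section 4 proves quadratic growth, and Section 5 introduces the two discretizations. Sections 6 and 7 state and verify the algorithms. Section 8 bounds $N$, and Section 9 returns to the example. The Appendix contains the extensions and the proof of the structure theorem.

*Notes on presentation.* Running times count bit operations. We use the standard facts that rational LPs and linear systems have solutions of polynomial size, computable in polynomial time, and that best rational approximations can be computed in polynomial time [10]. Replacing $b,c$ by $Tb,Tc$, we take $T=1$ unless stated otherwise.

## 2 An Illustrative Example

Consider
$$
\max\int_{0-}^1(1-t)\,dU(t)\quad\text{s.t.}\quad U(t)\le t,\quad U(t)\le\tfrac13 . \tag{4}
$$
The objective equals $\int_0^1U(t)\,dt$. The optimal solution is $U(t)=\min(t,\frac13)$, with value $\frac5{18}$.

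Given a grid, the algorithm maximizes the midpoint rule for this integral, which yields an upper bound. Linear interpolation between the midpoints yields a feasible solution. The gap between the two values is a sum of non-negative terms, one for each interval. In every iteration each interval is credited with its share of the gap, and it is bisected when its credit reaches 1.

| Iterations | Interior grid points | Upper bound | Feasible value | Gap | Shares |
|---|---|---|---|---|---|
| 1 | none | 1/3 | 1/4 | 1/12 | 1 |
| 2, 3 | 1/2 | 7/24 | 25/96 | 1/32 | 5/6, 1/6 |
| 4, 5 | 1/4, 1/2 | 9/32 | 35/128 | 1/128 | 1/6, 5/6, 0 |
| 6, 7 | 1/4, 3/8, 1/2 | 107/384 | 425/1536 | 1/512 | 0, 5/6, 1/6, 0 |

The grid contracts around the breakpoint $\frac13$. This is to be expected here, since each time can be optimized separately. In general a single bisection may change the solution over the whole horizon. We will show that most of the gap stays near the optimal breakpoints and the endpoints nevertheless.

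## 3 Structure of the Solution

We treat time as one of the coordinates, and write points as $w=(t,z)$. An instance of **Path-LP** consists of the following rational data, of encoding length $L$, with polyhedra given by inequalities:

- a polyhedron $Q$ of allowed points;
- a polyhedral cone $C$ of allowed increments, whose inequalities include $t\ge0$;
- a polyhedron $E$ of allowed pairs of endpoints, whose constraints fix their times at $0$ and $1$;
- a linear function $e$ of the pair of endpoints, and a vector $c$.

A *path* is a Lipschitz curve $w[s]=(t[s],z[s])\in Q$, $0\le s\le1$, with $(w[0],w[1])\in E$ and $w[s']-w[s]\in C$ for all $s<s'$. Its value is
$$
\operatorname{val}(w)=e(w[0],w[1])+\int_0^1c^\top z[s]\;dt[s].
$$
We write $V$ for the supremum of the values, and $\delta(w)=V-\operatorname{val}(w)$ for the *loss* of $w$.

M-CLP is the case where $z=U$, $Q=\{AU\le\beta+bt\}$, $C$ is the non-negative orthant, $E$ requires $U[0]\ge0$, and $e=\gamma^\top U[1]$. Indeed, the objective of (1) equals $\gamma^\top U(1)+\int_0^1c^\top U(t)\,dt$. The graph of a feasible $U$, with its jumps filled by vertical segments, is a path. Conversely, taking the last point of a path at each time gives a feasible $U$ with the same value.

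SCLP with a non-empty bounded control set is also a special case. Take $z=(U,x)$ with $U=\int u$ and $U[0]=0$. Put the state constraints in $Q$, and let $C=\{t\ge0,\ U\ge0,\ HU\le bt\}$. Then $U$ cannot jump.

By convexity, two operations take paths to paths. One may replace part of a path by its chord. One may also form a convex combination of two paths, after reparametrizing each of them monotonically.

**Definition 3.1.** A *polygon* is a piecewise linear path, given by its list of vertices. Its *breakpoints* are the vertex times in $(0,1)$. It is *regular* if its vertex times are $0,0,t_1,\dots,t_n,1,1$ with $0<t_1<\dots<t_n<1$.

A regular polygon consists of the graph of a continuous function $z(t)$ on $[0,1]$ and a vertical segment, possibly trivial, at each end. Its *profile* is $\varphi(t)=c^\top z(t)$. Its *kink* at time $t\in(0,1)$ is $\kappa(t)=\varphi'(t-)-\varphi'(t+)$.

Any polygon can be made regular without adding breakpoints or lowering its value. First merge consecutive vertical segments. If $c^\top z$ increases along an interior vertical segment, replace that segment and the preceding one by their chord. Otherwise do the same with the following segment. We may therefore define $N$ and $N(\varepsilon)$ using regular polygons only.

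Let **Test-LP** be the problem of maximizing $e(w^0,w^2)+c^\top z^1$ over polygons with three vertices $w^0,w^1,w^2$ at times $0,\frac12,1$.

**Proposition 3.2.** *Path-LP is infeasible, is unbounded, or has a finite value, exactly when Test-LP does.*

*Proof.* For a path $w$, the mean point $\int w\,dt$ has time $\frac12$. Together with the two endpoints it forms a feasible solution of Test-LP, with objective $\operatorname{val}(w)$. Conversely, a feasible solution of Test-LP is a path.

It remains to treat an unbounded Test-LP. Let $(w^0,w^1,w^2)$ be feasible, and let $(r^0,r^1,r^2)$ be a recession direction with positive objective. Its time components vanish. The polygon with vertices
$$w^0+\rho r^0,\quad w^0+\rho r^1,\quad w^2+\rho r^1,\quad w^2+\rho r^2$$
is feasible for all $\rho\ge0$, and its value tends to infinity with $\rho$. ∎

For a set $\mathcal I$ of inequalities of $Q$ and $C$, let $\mathcal L_{\mathcal I}$ be the subspace on which their linear parts vanish. We call $v$ a *basic slope* if, for some $\mathcal I$, we have $c^\top z=vt$ on $\mathcal L_{\mathcal I}$ and $t$ is not identically zero there. Let $\mathcal S$ be the set of basic slopes.

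Each $\mathcal I$ gives at most one basic slope. It equals $c^\top u$ for any solution $u$ of the linear system $(1,u)\in\mathcal L_{\mathcal I}$. By Cramer's rule and Hadamard's inequality we can compute in polynomial time an integer $\Lambda\ge1$ with
$$|v|\le\Lambda\ \text{ for all }v\in\mathcal S,\qquad\log\Lambda\le L^{O(1)} .$$

**Theorem 3.3.** *If $V$ is finite, there is an optimal regular polygon. The profile of every optimal regular polygon is concave, with slopes in $\mathcal S$.*

*Proof.* See Appendix A.3. ∎

Results of this form are known for SCLP [2, 16] and M-CLP [18]. From here on we assume that $V$ is finite, except in the feasibility test.

## 4 Quadratic Growth

In this section $w,w^*$ are any two regular polygons, with profiles $\varphi,\varphi^*$. Let $0=t_0<\dots<t_M=1$ be the vertex times of $w^*$. Put $W_j=[t_{j-1},t_j]$ and $\psi=\varphi-\varphi^*$.

**Theorem 4.1.** *For any choice of points $\theta_j\in W_j$,*
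$$
\sum_{j=1}^M\int_{W_j}\big(\psi(\theta_j)-\psi(t)\big)\,dt\ \le\ \Big(\sqrt{\delta(w)}+\sqrt{\delta(w^*)}\Big)^2 . \tag{5}
$$

*Proof.* We parametrize the polygons so that they move in turns. First both traverse their initial vertical segments. Then, for $j=1,\dots,M$:

- $w$ advances to time $\theta_j$ while $w^*$ waits at time $t_{j-1}$;
- $w^*$ advances to time $t_j$ while $w$ waits at time $\theta_j$.

Finally $w$ advances to time 1, and both traverse their final vertical segments.

Write $t,t^*$ for the two times, and $f,f^*$ for the two values of $c^\top z$, as functions of the common parameter. For $0<\lambda<1$ the curve $\lambda w+(1-\lambda)w^*$ is a path. Expanding the bilinear integral shows that its value is
$$
\lambda\operatorname{val}(w)+(1-\lambda)\operatorname{val}(w^*)+\lambda(1-\lambda)X,\qquad X=\int(f-f^*)\,d(t^*-t). \tag{6}
$$

While $t^*$ crosses $W_j$ we have $f=\varphi(\theta_j)$. Hence
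$$
\int f\,d(t^*-t)=\sum_j\int_{W_j}\big(\varphi(\theta_j)-\varphi(y)\big)\,dy .
$$
Let $v_j$ be the slope of $\varphi^*$ on $W_j$. The difference $t^*-t$ vanishes throughout the initial and final vertical segments. Integration by parts gives
$$
-\int f^*\,d(t^*-t)=\int(t^*-t)\,df^*=\sum_jv_j\int_{W_j}(y-\theta_j)\,dy=-\sum_j\int_{W_j}\big(\varphi^*(\theta_j)-\varphi^*(y)\big)\,dy .
$$
Thus $X$ is the left side of (5). The value (6) is at most $V$, so
$$X\le\frac{\delta(w)}{1-\lambda}+\frac{\delta(w^*)}{\lambda}.$$
Taking the infimum over $\lambda$ gives (5). ∎

**Corollary 4.2 (Quadratic growth).** *Suppose that $\varphi$ is concave, with kinks $\kappa(m)$. Let $d(m)=\min_{0\le j\le M}|m-t_j|$. Then*
$$
\frac12\sum_m\kappa(m)\,d(m)^2\ \le\ \Big(\sqrt{\delta(w)}+\sqrt{\delta(w^*)}\Big)^2 . \tag{7}
$$

*Proof.* On $W_j=[l,r]$ the function $\psi$ is concave, and has the same interior kinks as $\varphi$. Choose $\theta=\theta_j$ to maximize $\psi$ on $W_j$. If $\theta<r$, then
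$$
\int_\theta^r\big(\psi(\theta)-\psi(t)\big)\,dt=\tfrac12|\psi'(\theta+)|(r-\theta)^2+\tfrac12\sum_{\theta<m<r}\kappa(m)(r-m)^2 .
$$
The symmetric formula holds on $[l,\theta]$ if $\theta>l$. When $\theta$ is interior, $|\psi'(\theta-)|+|\psi'(\theta+)|=\kappa(\theta)$. So the integral over $W_j$ is at least $\frac12\sum_{l<m<r}\kappa(m)d(m)^2$. Kinks at the points $t_j$ have $d=0$, and (7) follows from (5). ∎

**Corollary 4.3.** *All optimal regular polygons have their non-zero kinks at the same set of times $Z$. Moreover $N=|Z|<|\mathcal S|$.*

*Proof.* In an optimal regular polygon, a breakpoint with zero kink can be removed by a chord without changing the profile or the value. Do this for two optimal polygons, and apply (7) in both orders. The right side is zero, so their sets of breakpoints coincide. Hence $N=|Z|$. The $N+1$ slopes of the profile are distinct elements of $\mathcal S$. ∎

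## 5 Lower and Upper Bounds

Let $\Pi$ be a grid $0=t_0<\dots<t_M=1$. Its *cells* $[t_{i-1},t_i]$ have lengths $\tau_i$ and midpoints $m_i$. We define two LPs whose variables are the vertices of a regular polygon $w$, with profile $\varphi$.

- **Lower-LP($\Pi$).** Maximize $\operatorname{val}(w)$ over regular polygons with breakpoints $t_1,\dots,t_{M-1}$.
- **Upper-LP($\Pi$).** Maximize $e(w[0],w[1])+\sum_i\tau_i\varphi(m_i)$ over regular polygons with breakpoints $m_1,\dots,m_M$ and with $|\varphi'|\le\Lambda$.

Denote their values by $V^-(\Pi)$ and $V^+(\Pi)$.

**Theorem 5.1.**

*(i) Both LPs have optimal solutions, and $V^-(\Pi)\le V\le V^+(\Pi)$.*

*(ii) Every optimal solution $w$ of Upper-LP has a concave profile. Its kinks $\kappa_i=\kappa(m_i)$ satisfy $\sum_i\kappa_i\le2\Lambda$, and*
$$
\delta(w)\le V^+(\Pi)-\operatorname{val}(w)=\eta,\qquad\text{where}\quad\eta=\sum_i\eta_i,\quad\eta_i=\frac{\kappa_i\tau_i^2}{8}. \tag{8}
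$$

*(iii) If $Z\subseteq\Pi$, then $V^-(\Pi)=V=V^+(\Pi)$. This remains true if the constraints $|\varphi'|\le\Lambda$ are omitted.*

*Proof.* (i) The chord between the endpoints of any path is feasible for Lower-LP, and clearly $V^-\le V$.

Take an optimal regular polygon. Keep its first two and last two vertices, and put at time $m_i$ the mean of $z(t)$ over the $i$th cell. Each non-vertical segment of the new polygon is an average of forward increments of the graph of $z(t)$. It therefore lies in $C$ and, by Theorem 3.3, obeys the slope bound. The new polygon is feasible for Upper-LP, with objective $V$.

The slope bound implies that the objective of Upper-LP is at most $\operatorname{val}(w)+\Lambda\le V+\Lambda$. So Upper-LP is bounded.

(ii) Suppose that $\kappa_i<0$. Move the vertex at time $m_i$ onto the chord between its neighbors. This preserves all the constraints and increases $\varphi(m_i)$, a contradiction. So $\varphi$ is concave, and $\sum_i\kappa_i\le2\Lambda$.

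On the $i$th cell, $\varphi$ is an affine function minus $\frac12\kappa_i|t-m_i|$. Its integral over the cell is therefore $\tau_i\varphi(m_i)-\kappa_i\tau_i^2/8$, which gives (8).

(iii) There is an optimal regular polygon $w^*$ with vertex times $\Pi$, so $V^-=V$. Let $w$ be any regular polygon, and apply (5) with $\theta_i=m_i$. The terms in $\varphi^*$ cancel, because $\varphi^*$ is affine on each cell. We obtain
$$\sum_i\tau_i\varphi(m_i)-\int_0^1\varphi(t)\,dt\le V-\operatorname{val}(w).$$
So the objective of Upper-LP is at most $V$. ∎

**Corollary 5.2.** *For M-CLP, if $Z\subseteq\Pi$, then one LP of polynomial size gives an optimal solution of M-CLP$^*$. Its value is $V$, and its breakpoints are among the points $1-t_i$.*

*Proof.* Omit the slope bounds from Upper-LP. The second and the next to last vertices are then redundant. With $m_0=0$ and $m_{M+1}=1$, the LP becomes
$$
\max\ \gamma^\top U_{M+1}+\sum_{i=1}^M\tau_ic^\top U_i\quad\text{s.t.}\quad0\le U_0\le\dots\le U_{M+1},\quad AU_i\le\beta+bm_i .
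$$
Its value is $V$, by Theorem 5.1(iii). Take $U_0$ and the increments $U_i-U_{i-1}$ as variables. LP duality gives vectors $y_0,\dots,y_{M+1}\ge0$ with $\sum_i(\beta+bm_i)^\top y_i=V$, whose tail sums $Y_i=\sum_{j\ge i}y_j$ satisfy
$$A^\top Y_0\ge\gamma+c,\qquad A^\top Y_{i+1}\ge\gamma+(1-t_i)c\quad(0\le i\le M).$$
On $[0,1)$, let $P$ interpolate linearly the values $Y_{i+1}$ at the times $1-t_i$. Put $P(1)=Y_0$. Then $P$ is feasible for (2), with objective $\sum_i(\beta+bm_i)^\top y_i=V$. It is optimal by weak duality. ∎

## 6 Algorithm for Approximate Solutions

### 6.1 The algorithm

We call the following procedure Refine($\varepsilon$).

**Input.** A Path-LP with finite value, and a rational $\varepsilon$ with $0<\varepsilon<\Lambda$.

**Output.** A regular polygon $w$ with $\delta(w)\le\varepsilon$.

**Initialization.** The grid $\Pi$ has the single cell $[0,1]$, with credit 0.

**Iteration.**

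- *Solve.* Find an optimal solution $w$ of Upper-LP($\Pi$), and compute $\eta_i$ and $\eta$ from (8).
- *Termination test.* If $\eta\le\varepsilon$, return $w$.
- *Update credits.* Add $\eta_i/\eta$ to the credit of the $i$th cell, for every $i$.
- *Bisect.* Replace every cell whose credit is at least 1 by its two halves, each with credit 0.

### 6.2 Verification of the algorithm

**Theorem 6.1.** *Let $D=\lceil\log_4(\Lambda/\varepsilon)\rceil$. Refine($\varepsilon$) returns a polygon with loss at most $\varepsilon$ after at most*
$$16\,(N(\varepsilon)+1)\,D+1$$
*iterations. The same number bounds the number of cells, and the number of breakpoints of the output. The running time is polynomial in $L$, $N(\varepsilon)$ and the encoding length of $\varepsilon$.*

*Proof.* A returned polygon has loss at most $\varepsilon$, by (8).

For the analysis, fix a regular polygon $w^*$ with $N(\varepsilon)$ breakpoints and $\delta(w^*)\le\varepsilon$. Let $d(\cdot)$ be the distance to its vertex times, including $0$ and $1$. Call a dyadic interval with length $\tau$ and midpoint $m$

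- *far* if $d(m)\ge2\tau$,
- *short* if $\tau\le2^{-D}$,
- *useful* if it is neither far nor short.

For each of the lengths $1,\frac12,\dots,2^{-(D-1)}$, every breakpoint of $w^*$ accounts for at most four useful intervals. The points $0$ and $1$ account for at most two each. So there are at most $4(N(\varepsilon)+1)D$ useful intervals in all.

Consider an iteration that does not terminate. Then $\delta(w)\le\eta$ and $\delta(w^*)\le\varepsilon<\eta$. The profile of $w$ is concave, so Corollary 4.2 gives
$$
16\sum_{i\text{ far}}\eta_i=\sum_{i\text{ far}}2\kappa_i\tau_i^2\le\frac12\sum_i\kappa_i\,d(m_i)^2\le4\eta .
$$
For the short cells,
$$
\sum_{i\text{ short}}\eta_i\le\frac{2\Lambda\,4^{-D}}8\le\frac\varepsilon4<\frac\eta4 .
$$
The iteration distributes one unit of credit. Far cells and short cells each receive at most a quarter of it, so useful cells receive at least half.

An interval receives less than 2 units over the whole run, because it is bisected as soon as its credit reaches 1. Hence at most $16(N(\varepsilon)+1)D$ iterations fail to terminate. Each bisection uses up at least one unit of credit, so the number of bisections obeys the same bound.

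The number of binary digits of a grid point is at most the number of bisections. Thus every LP has polynomial size. Each credit is a sum of polynomially many rationals of polynomial size. The bound on the running time follows. ∎

**Note.** The output has at most $O(\log(\Lambda/\varepsilon)+1)$ times as many pieces as the simplest solution with the same guarantee.

## 7 Algorithm for Exact Solutions

### 7.1 Properties of the breakpoints

The next proof combines Corollary 4.3 with the argument by which Vavasis [21] bounds the size of solutions of quadratic programs.

**Proposition 7.1.** *There is an integer $\ell_0\ge1$, bounded by a polynomial in $L$ and $N$, such that:*

*(i) every point of $Z$ is rational, with denominator at most $2^{\ell_0}$;*

*(ii) some optimal regular polygon has kink at least $2^{-\ell_0}$ at every point of $Z$.*

*Proof.* (i) Consider polygons with $N+4$ vertices, the first two at time 0 and the last two at time 1. The other times are variables. The vertex lists $\xi$ of these polygons form a polyhedron, on which the value is a quadratic function $f(\xi)$.

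Let $\xi^*$ be an optimal regular polygon with breakpoints $Z$, and let $B\xi=g$ be the constraints tight at $\xi^*$. Then $\xi^*$ is a local maximum of $f$ on this affine space. So it belongs to the affine set
$$\mathcal A=\{\xi:\ B\xi=g,\ \ \nabla f(\xi)=B^\top y\text{ for some }y\}.$$
For every $\xi\in\mathcal A$,
$$f(\xi)-f(\xi^*)=\tfrac12\big(\nabla f(\xi)+\nabla f(\xi^*)\big)^\top(\xi-\xi^*)=0 .$$

The points of $\mathcal A$ near $\xi^*$ are feasible, and their $N$ variable times are distinct and interior. They are therefore optimal regular polygons, and by Corollary 4.3 their breakpoints are $Z$. So the time coordinates are constant near $\xi^*$ in $\mathcal A$, and hence on all of $\mathcal A$.

The set $\mathcal A$ is defined by a rational linear system of size polynomial in $L$ and $N$. It therefore contains a rational point of polynomial size, which proves (i).

(ii) By (i), Lower-LP on the grid $Z\cup\{0,1\}$ has an optimal solution of polynomial size. This is an optimal polygon. Its kinks at $Z$ are positive by Theorem 3.3 and Corollary 4.3, and they are rationals of polynomial size. ∎

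### 7.2 The algorithm

**Input.** Any Path-LP.

**Output.** A statement that it is infeasible or unbounded, or else an optimal regular polygon with $N$ breakpoints. For M-CLP, also an optimal dual solution.

**Feasibility test.** Solve Test-LP. Stop if it is infeasible or unbounded.

**Initialization.** Compute $\Lambda$, and set $\ell:=1$.

**Iteration.**

- *Approximate.* Run Refine($2^{-5\ell-5}$).
- *Round.* For each breakpoint $m$ of its output, find the fraction in $(0,1)$ with denominator at most $2^\ell$ that lies within $2^{-2\ell-2}$ of $m$, if there is one. Let $\Pi'$ consist of these fractions, $0$ and $1$.
- *Test.* Solve Lower-LP($\Pi'$) and Upper-LP($\Pi'$). If their values differ, double $\ell$ and start the next iteration.
- *Conclude.* Otherwise take the solution of Lower-LP($\Pi'$), remove its breakpoints with zero kink, and return it. For M-CLP, apply Corollary 5.2 to the remaining grid.

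### 7.3 Verification of the algorithm

**Theorem 7.2.** *The algorithm decides in time polynomial in $L$ whether a Path-LP is infeasible, is unbounded, or has a finite value. In the last case it returns an exact optimal solution with the least possible number $N$ of breakpoints, in time polynomial in $L$ and $N$. For M-CLP it also returns an optimal solution of M-CLP$^*$, with the same value and at most $N$ breakpoints.*

*Proof.* The feasibility test is correct by Proposition 3.2. If the two LP values agree, both equal $V$ by Theorem 5.1(i). The returned polygon is then optimal, and its breakpoints are $Z$ by Corollary 4.3. The statement about the dual is Corollary 5.2.

Distinct fractions with denominators at most $2^\ell$ differ by at least $2^{-2\ell}$. So the fraction sought in the rounding step is unique, and continued fractions find it in polynomial time. Since $N(\varepsilon)\le N$, Theorem 6.1 shows that one iteration takes time polynomial in $L$, $N$ and $\ell$.

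It remains to show that the test succeeds once $\ell\ge\ell_0$. We apply Corollary 4.2 with the roles reversed. Let $w$ be the optimal polygon of Proposition 7.1(ii), and let $w^*$ be the output of Refine. If a point of $Z$ has distance $d$ from the vertex times of $w^*$, then
$$\tfrac12\,2^{-\ell}d^2\le2^{-5\ell-5},\qquad\text{so}\qquad d\le2^{-2\ell-2}.$$
By Proposition 7.1(i), this point has denominator at most $2^\ell$. In particular its distance from $0$ and $1$ is at least $2^{-\ell}$. So the nearest vertex time of $w^*$ is a breakpoint, and rounding that breakpoint recovers the point exactly.

Thus $Z\subseteq\Pi'$, and the test succeeds by Theorem 5.1(iii). The algorithm stops with $\ell\le2\ell_0$. ∎

## 8 The Number of Breakpoints

By Corollary 4.3 and Theorem 7.2, a polynomial bound on the number of basic slopes gives a polynomial time algorithm. There may be few basic slopes even when there are exponentially many bases.

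A *fluid job shop* has $I$ machines and $K$ buffers. The buffers are divided into routes, and numbered consecutively along each route. Buffer $k$ is served by machine $\sigma(k)$, with processing time $p_k>0$. The problem is
$$
\begin{aligned}
\min\ &\int_0^Th^\top x(t)\,dt\\
\text{s.t. }&x_k(t)=\alpha_k+a_kt+U_{k-1}(t)-U_k(t)\ge0,\\
&\sum_{k:\sigma(k)=i}p_ku_k(t)\le1,\qquad u(t)\ge0,\qquad U(t)=\int_0^tu(s)\,ds .
\end{aligned}
$$
The term $U_{k-1}$ is absent for the first buffer of a route. Only first buffers have external arrivals, and we let $R$ be the number of them with $a_k\ne0$. Draining a job shop with any number of routes is the case $R=0$. A re-entrant line has $R\le1$.

**Theorem 8.1.** *A fluid job shop has $N<(2K^2+2)^{I+R}$. For fixed $I$ and $R$ it is solved exactly in polynomial time.*

*Proof.* Eliminating $x$ gives a Path-LP with $z=U$, up to a constant in the objective. A basic slope is the constant value of $c^\top u$ on the solutions of a consistent linear system. This system has equations of the forms $u_k=0$ and $u_k=u_{k-1}$. It also has a subset of $I+R$ further equations, which come from the machines and from the buffers with arrivals.

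The solutions of the equations of the first two forms are spanned by the indicator vectors of some disjoint segments of routes. In these coordinates the further equations have a solution supported on at most $I+R$ linearly independent columns. This solution is determined by the choice of further equations and of at most $I+R$ segments. There are at most $K^2$ segments, so $|\mathcal S|\le2^{I+R}(K^2+1)^{I+R}$. ∎

**Theorem 8.2.** *In (1), let $A,b,c$ be integral, and let all subdeterminants of $A$ be at most $\Delta$ in absolute value, where $\Delta\ge1$. For all rational $\beta,\gamma,T$ for which the value is finite,*
$$N<\Delta\,\big(2\Delta\|b\|_1\|c\|_1+1\big).$$
*Hence M-CLP is solved exactly in time polynomial in $L$, $\Delta$, $\|b\|_1$ and $\|c\|_1$.*

*Proof.* Up to the common factor $T^2$, a non-zero basic slope has the form $\bar c^\top B^{-1}\bar b$. Here $B$ is a non-singular square submatrix of $A$, and $\bar b,\bar c$ are the corresponding subvectors. By Cramer's rule this is an integer of absolute value at most $\Delta\|b\|_1\|c\|_1$, divided by an integer between $1$ and $\Delta$. ∎

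Single commodity network programs with storage, of the kind studied in [3], have $\Delta=1$.

In general the dependence on $N$ cannot be removed, since a parametric LP can have exponentially many breakpoints [12]. The next example shows more: a method that passes through the optimal solutions for all shorter horizons cannot run in time polynomial in $L$ and $N$. It uses the sawtooth representation of the parabola; see [23].

**Proposition 8.3.** *For each $n\ge1$ there is an SCLP of size polynomial in $n$ that has $N=2^{n-1}$ for $T=1$, and $N=1$ for $T=4$.*

*Proof.* Take controls $u_1,u_2\ge0$ with $u_1+u_2\le1$ and $U_1+U_2\le1$. Put $x_0=U_1$, and require $0\le x_i\le\min(2x_{i-1},2-2x_{i-1})$ for $i=1,\dots,n$. Maximize
$$\int_0^T\Big(\sum_{i=1}^n4^{-i}x_i+3U_2-4u_2\Big)\,dt .$$
Let $f_n(y)$ be the largest possible value of the sum when $x_0=y$. Then $f_0=0$, and
$$f_n(y)=\tfrac14\max\{x+f_{n-1}(x):\ 0\le x\le\min(2y,2-2y)\}.$$
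By induction, $f_n$ is the linear interpolant of $y(1-y)$ at the multiples of $2^{-n}$. Indeed, $x+f_{n-1}(x)$ is then non-decreasing, so the largest $x$ is optimal, and substitution gives the claim.

For $T=1$, the total coefficient $3(1-t)-4$ of $u_2(t)$ is negative. So $U_2=0$, $U_1=\min(t,\frac12)$ is optimal. The profile $f_n(\min(t,\frac12))$ has $2^{n-1}$ non-zero kinks.

For $T=4$, the inequality $f_n(y)\le y$ bounds the objective by
$$\int_0^4\max(4-t,\,8-3t)\,(u_1+u_2)\,dt\le\int_0^1(8-3t)\,dt .$$
This is attained by $U_1=0$, $U_2=\min(t,1)$, whose profile has one non-zero kink. Corollary 4.3 gives $N$ in both cases. ∎

## 9 Illustrative Example Revisited

In problem (4) we have $\mathcal S=\{0,1\}$ and $Z=\{\frac13\}$, and we may take $\Lambda=1$.

In iteration 6 of Refine, the solution of Upper-LP has kinks $\frac56$ at time $\frac5{16}$ and $\frac16$ at time $\frac7{16}$. Take $w^*$ to be the optimal solution. The two sides of (7) are
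$$
\frac12\Big(\frac56\cdot\frac1{48^2}+\frac16\cdot\frac{25}{48^2}\Big)=\frac5{4608}
\qquad\text{and}\qquad
\frac5{18}-\frac{425}{1536}=\frac5{4608}.
$$
So the constant in Corollary 4.2 is best possible.

The exact algorithm fails its test for $\ell=1$. For $\ell=2$ the rounding step finds $\frac13$, and both LPs have value $\frac5{18}$. The algorithm returns $U(t)=\min(t,\frac13)$.

## A Appendix

### A.1 Algorithm for piecewise data

In a *multi-stage* problem the horizon is divided into stages at given rational times. Each stage has its own variables and its own $Q$, $C$ and $c$. A solution consists of one path for each stage. The list of all their endpoints must lie in a given polyhedron. The objective is a linear function of this list plus the sum of the integrals over the stages.

This includes SCLP with bounded control sets, piecewise constant matrices and control bounds, and piecewise linear control costs and state right hand sides.

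**Theorem A.1.** *A multi-stage problem with finite value has an optimal solution made of regular polygons. Let $N$ be the least total number of breakpoints inside the stages of such a solution. Then an exact optimal solution can be computed in time polynomial in $L$ and $N$.*

*Proof.* Rescale each of the $k$ stages to $[0,1]$, and run them side by side, with $w=(t,z^1,\dots,z^k)$. The constraints linking the stages become the polyhedron $E$ of a single Path-LP of polynomial size.

A path of this problem gives a multi-stage solution with the same value. Conversely, regular polygons for the stages combine into one regular polygon, whose set of breakpoints is the union of theirs. The first step of the proof of Theorem 3.3 shows that each stage path is approximated in value by regular polygons with the same endpoints. So the two problems have the same value.

Theorem 3.3 now gives existence. The Path-LP has an optimal polygon with at most $N$ breakpoints, and Theorem 7.2 applies. ∎

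### A.2 Quadratic cost functions

**Theorem A.2.** *Replace $\gamma+(T-t)c$ in (1) by a vector of polynomials of degree at most two. Computing the optimal value is then NP-hard, even for instances that have an optimal solution consisting of a single impulse, with time and size of polynomial encoding length.*

*Proof.* We adapt the construction of Pardalos and Vavasis [13] for quadratic programs with one negative eigenvalue. Given a subset sum instance $a^\top x=a_0$, $x\in\{0,1\}^n$, let $X$ be the polytope
$$x\in[0,1]^n,\qquad a^\top x=a_0,\qquad\max(0,x_i+x_j-1)\le y_{ij}\le1\quad(i<j).$$
We may assume that $X$ is non-empty. With $\omega_i=6^{-i}$, define the linear functions
$$r=\sum_i\omega_ix_i,\qquad h=\sum_i\omega_i^2x_i+2\sum_{i<j}\omega_i\omega_jy_{ij}.$$
Both take values in $[0,1)$ on $X$.

Put $\mu_i=\min(x_i,1-x_i)$. Then $x_i(1-x_i)\ge\mu_i/2$ and $y_{ij}-x_ix_j\ge-\mu_i$. Also $\sum_{j>i}\omega_j\le\omega_i/5$. Hence
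$$h-r^2\ge\Big(\frac12-\frac25\Big)\sum_i\omega_i^2\mu_i .$$
For binary $x$ and $y_{ij}=x_ix_j$ we have $h=r^2$. So $\max_X(r^2-h)=0$ if and only if the subset sum instance is solvable.

Add slack variables to write $X=\{\xi\ge0:B\xi=g\}$. Take $T=1$ and cumulative controls $(\Xi,U_0)$, subject to $B\,\Xi(t)=gU_0(t)$ and $U_0(t)\le1$. Maximize
$$\int_{0-}^1\big(2t\,r(d\Xi)-h(d\Xi)+(1-t^2)\,dU_0\big).$$
Since $X$ is bounded, feasibility implies $d\Xi=\xi(t)\,dU_0$ with $\xi(t)\in X$. The integrand with respect to $dU_0$ is
$$1+r^2-h-(t-r)^2 .$$
The optimal value is therefore $1+\max_X(r^2-h)$, which is positive. The function $r^2-h$ is convex, so its maximum is attained at a vertex $\xi$ of $X$. The single impulse $(\xi,1)$ at time $r(\xi)$ is optimal. ∎

### A.3 Proof of Theorem 3.3

The first step is a perturbation argument of the kind used in [2].

**Lemma A.3.** *Suppose that the part of an optimal path over $0<t<1$ is the graph of a Lipschitz function $z(t)$. Then $\varphi(t)=c^\top z(t)$ is concave and piecewise linear, with slopes in $\mathcal S$.*

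*Proof.* If $\varphi$ is not concave, then on the interior of some subinterval it lies strictly below its chord. Replacing that part of the path by its chord increases the value. So $\varphi$ is concave, and it suffices to prove that $\varphi'(t)\in\mathcal S$ almost everywhere.

For almost every $t$, the vector $(1,\dot z(t))$ exists and lies in $C$. Let $\mathcal I(t)$ consist of the inequalities of $Q$ tight at $(t,z(t))$ and the inequalities of $C$ tight at $(1,\dot z(t))$. The slack of a tight inequality of $Q$ has a minimum at $t$, so $(1,\dot z(t))\in\mathcal L_{\mathcal I(t)}$.

If $\varphi'(t)\notin\mathcal S$, then this subspace contains a vector $(\bar t,\bar z)$ with $c^\top\bar z\ne\varphi'(t)\,\bar t$. Subtracting $\bar t\,(1,\dot z(t))$ gives a vector $(0,r)\in\mathcal L_{\mathcal I(t)}$ with $c^\top r\ne0$.

Suppose that this happens on a set of positive measure. By countable additivity and continuity, there are a subset $\Omega$ of positive measure and a number $\rho>0$ such that:

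- $\mathcal I(t)=\mathcal I$ is constant on $\Omega$, so one vector $r$ serves for all of $\Omega$;
- the inequalities of $C$ outside $\mathcal I$ have slack at least $\rho$ on $\Omega$;
- the inequalities of $Q$ outside $\mathcal I$ have slack at least $\rho$ on a closed subinterval of $(0,1)$ containing $\Omega$.

Let $f=1$ on the earlier half of $\Omega$ by measure, $f=-1$ on the later half, and $f=0$ elsewhere. Then $F(t)=\int_0^tf$ is non-negative, vanishes outside the subinterval, and has positive integral. For small $\lambda$ of either sign, $z(t)+\lambda F(t)r$ defines a path. Its value differs from the optimal value by $\lambda\,c^\top r\int F$, a contradiction. ∎

*Proof of Theorem 3.3.* The values of finer and finer polygons inscribed in a path converge to the value of the path. Averaging such a polygon, with a small weight, with the chord between its endpoints makes its vertex times strictly increasing. So $V$ is the supremum over polygons without vertical segments.

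Fix one such polygon. For large $\Gamma$ it remains feasible when we add the inequalities $|z_j|\le\Gamma$ to $Q$ and $|z_j|\le\Gamma t$ to $C$. The paths of the restricted problem are graphs of uniformly bounded and uniformly Lipschitz functions. By the Arzelà–Ascoli theorem, one of them is optimal.

Apply Lemma A.3 to the restricted problem. The optimal profile has at most $2^q$ linear pieces, where $q$ is the number of inequalities of the restricted $Q$ and $C$. This number does not depend on $\Gamma$. Replacing each piece of the path by its chord gives a polygon with the same value.

Hence $V$ is the supremum over polygons of the original problem with $2^q+1$ vertices. Their vertex lists form a polyhedron, and the value is a quadratic function on it. By the Frank–Wolfe theorem [9], a quadratic function that is bounded above on a non-empty polyhedron attains its supremum. So there is an optimal polygon, and it can be made regular as in Section 3. Lemma A.3, applied to the original problem, gives the remaining assertions. ∎
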